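\documentclass[11pt]{amsart}
\usepackage{amscd,amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title[The Oka principle for rational varieties]
{The Oka principle for rational varieties in motivic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth proper rational varieties over an infinite field are $\A^1$-naive: on smooth affine schemes, their singular construction computes the motivic mapping spaces. The same holds for every smooth variety that receives a morphism from an affine space with a rational section. As applications, we obtain an algebraic Oka principle with interpolation, a homotopical characterization of retract rationality, and a proof that the Koras-Russell threefolds of the first kind are retracts of affine spaces.
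\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Our aim in this paper is to compare the morphisms into a rational variety with the maps into it in the motivic homotopy category of \cite{MV}. The morphisms from an affine scheme $U$ to a variety $X$ and their $\A^1$-homotopies are the vertices and the edges of a simplicial set $\Sing X(U)$. One calls $X$ \emph{$\A^1$-naive} if this simplicial set is the motivic mapping space for all smooth affine $U$. This is an algebraic counterpart of the Oka principle of \cite{Gromov} and \cite{Larusson}, with motivic maps in the role of continuous ones. (With continuous maps, the algebraic statement is false for projective targets by \cite{LT}.) Isotropic reductive groups and many of their homogeneous spaces are $\A^1$-naive by \cite{Morel}, \cite{AHW2} and \cite{AHW3}, where this is deduced from the homotopy invariance of torsors. Some smooth projective varieties are not (\cite{BHS}), among them all non-minimal complex ruled surfaces over curves of positive genus (\cite{BS}). For a smooth proper rational variety $X$, the sheaf of components of $\Sing X$ is trivial by \cite{BR}. But whether $X$ is $\A^1$-naive has been open, to our knowledge even for the blow-ups of $\P^2$ in general points. We answer this affirmatively.

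We work over an infinite field $k$. A \emph{split parametrization} of a variety $X$ is a morphism $\A^m \to X$ that has a rational section. After some recollections in \S\ref{sec:recall}, we show in \S\ref{sec:split} that a smooth proper variety has one if and only if it is retract rational. Such a variety need not carry any group action, so torsors are not available. In their place we use a homotopy extension theorem, which we prove in \S\ref{sec:extension}:

\begin{thm}\label{thm:Main-1}
Let $X$ be a smooth variety with a split parametrization. Then $\Sing X(U)$ is a Kan complex for every affine $k$-scheme $U$. If $W \subset U$ is a closed subscheme that is smooth over $k$, then $\Sing X(U) \to \Sing X(W)$ is a Kan fibration.
\end{thm}

In \S\ref{sec:excision}, we deduce that $\Sing X$ satisfies Nisnevich excision on smooth affine schemes. This gives our main result:

\begin{thm}\label{thm:Main-2}
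A smooth variety with a split parametrization is $\A^1$-naive. In particular, every smooth proper rational, stably rational or retract rational variety is $\A^1$-naive.
\end{thm}

In \S\ref{sec:oka}, we combine the two theorems into an Oka principle with interpolation, for which our hypothesis is also necessary. In \S\ref{sec:retract}, we apply it to $\A^1$-contractible varieties:

\begin{thm}\label{thm:Main-3}
A smooth variety $X$ has a split parametrization if and only if it is $\A^1$-connected and has the following property: for a closed immersion $W \subset U$ of smooth affine schemes, a class in $[U,X]_{\A^1}$ that restricts to the class of a morphism $x: W \to X$ contains a morphism that extends $x$. The Russell cubic $\{x^2y = z^2+w^3+x\} \subset \A^4_{\C}$ is a retract of an affine space.
\end{thm}

Several ideas in the proofs are borrowed. Sprays, their extension by a power of a function, and the shears of \S\ref{subsec:examples} come from \cite[\S 3.5]{Gromov}. The dilation and patching of \S\ref{subsec:local-global} are modeled on \cite{Quillen}, and the approximation along analytic isomorphisms on \cite{Lindel}. Proposition~\ref{prop:purity} is a variant of the theorem of Banecki \cite{Banecki} that a smooth retract rational variety is retract rational near each point. The passage from Proposition~\ref{prop:diagonal} to the extension of homotopies imitates the theory of locally equiconnected spaces (\cite{Dugundji}).

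\emph{Conventions and notations:} All schemes, algebras and morphisms are over the infinite field $k$. Algebras are commutative, and the zero algebra is smooth. A variety is a separated integral scheme of finite type. For a scheme $X$ and an algebra $R$, the set of morphisms $\Spec R \to X$ is $X(R)$. A \emph{homotopy} is an element $H \in X(R[t])$, and $H(c)$ is the result of substituting $c$ for $t$.

For each affine scheme of finite type, we fix a closed embedding into an affine space. Its points are then tuples of coordinates, and congruences between them are meant coordinate-wise. For an ideal $I$, the set of $m$-tuples in $I$ is $I^{\oplus m}$. A local ring of a scheme is its local ring at any point, closed or not. We let $R[\Delta^n] = R[t_0, \cdots, t_n]/(\sum_i t_i -1)$ and $\Delta^n = \Spec k[\Delta^n]$, while $\Delta[n]$ is the standard simplicial set.

\section{Recollection of the singular construction}\label{sec:recall}

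We collect the results from the literature that we need, together with a few elementary lemmas.

\subsection{$\A^1$-naive varieties}\label{subsec:naive}
For a scheme $X$ and $U = \Spec R$, we let $\Sing X(U) = \Sing X(R)$ be the simplicial set $X(R[\Delta^{\bullet}])$. The map $\Sing X(R) \to \Sing X(R[t])$ is a weak-equivalence (\cite[\S 2.3]{MV}). Let $\Sing X \to LX$ be a fibrant replacement in the motivic model structure on simplicial presheaves on smooth schemes. The set of maps from a smooth scheme $U$ to $X$ in the motivic homotopy category is $[U,X]_{\A^1} = \pi_0 LX(U)$. We say that $X$ is \emph{$\A^1$-connected} if the Nisnevich sheaf associated to $U \mapsto [U,X]_{\A^1}$ is a point.

\begin{defn}[{\cite[Definition~2.1.1]{AHW2}}]
We say that $X$ is \emph{$\A^1$-naive} if $\Sing X(U) \to LX(U)$ is a weak-equivalence for every smooth affine scheme $U$.
\end{defn}

\begin{thm}[{\cite[Proposition~2.1.3]{AHW2}, \cite[\S 2.1]{AHW1}}]\label{thm:AHW}
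A scheme $X$ is $\A^1$-naive if and only if the square
\begin{equation}\label{eqn:square}
\begin{CD}
\Sing X(R) @>>> \Sing X(R') \\
@VVV @VVV \\
\Sing X(R_f) @>>> \Sing X(R'_f)
\end{CD}
\end{equation}
is homotopy Cartesian for every \'etale map $R \to R'$ of smooth algebras and every $f \in R$ such that $R/fR \to R'/fR'$ is bijective.
\end{thm}

\subsection{Jouanolou devices}\label{subsec:jouanolou}
For every smooth variety $X$, there is a torsor $\wt{X} \to X$ under a vector bundle such that $\wt{X}$ is affine (\cite[Proposition~4.4]{Weibel}). It is called a \emph{Jouanolou device} of $X$.

\begin{lem}\label{lem:jouanolou}
For every algebra $R$, the map $\Sing \wt{X}(R) \to \Sing X(R)$ is a trivial Kan fibration.
\end{lem}
\begin{proof}
Let $x \in X(R[\Delta^n])$. The pull-back of $\wt{X}$ along $x$ has a section, so it is a vector bundle. Write its module of sections $E$ as a direct summand of a finite free $R[\Delta^n]$-module. A lift of the boundary of $x$ is a compatible family of elements of the modules $E/t_iE$. Each coordinate of this family is a map $\partial\Delta[n] \to R[\Delta^{\bullet}]$, and it extends to $\Delta[n]$ because $R[\Delta^{\bullet}]$ is a contractible Kan complex. The projection of this extension to $E$ is a lift of $x$ with the given boundary.
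\end{proof}

\subsection{Dilation and approximation}\label{subsec:approx}

\begin{lem}\label{lem:dilation}
Let $X$ be an affine scheme of finite type, let $S$ be an algebra, and let $f \in S$. $(1)$ Let $a \in X(S)$ and $G \in X(S_f[t])$, with $G(0) = a$ over $S_f$. For $N \gg 0$, the homotopy $G(f^Nt)$ is the image of some $G' \in X(S[t])$ with $G'(0) = a$. $(2)$ If $G, G' \in X(S[t])$ agree at $t=0$ and agree over $S_f$, then $G(f^Nt) = G'(f^Nt)$ for $N \gg 0$.
\end{lem}
\begin{proof}
An element of $tS[t]$ that vanishes in $S_f[t]$ is killed by the substitution $t \mapsto f^Nt$ for $N \gg 0$. This proves (2). For (1), the coordinates of $G(f^Nt) - a$ come from $tS[t]$ when $N \gg 0$. So $G(f^Nt)$ is the image of a tuple $G'$ in $S[t]$ with $G'(0) = a$. The finitely many equations of $X$, evaluated at $G'$, lie in $tS[t]$ and vanish in $S_f[t]$. A further substitution kills them.
\end{proof}

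An algebra map $\phi: A \to A'$ is an \emph{analytic isomorphism along $f \in A$} if $f$ is a non-zero-divisor in both $A$ and $A'$, and $A/fA \to A'/fA'$ is bijective. This property persists after adjoining polynomial variables.

\begin{lem}\label{lem:approx}
Let $\phi: A \to A'$ be an analytic isomorphism along $f$. $(1)$ We have $A'_f = \phi(A_f) + f^NA'$ for all $N \ge 0$. An element of $A_f$ whose image lies in $A'$ belongs to $A$. $(2)$ For a polynomial $P \in A'_f[z_1, \cdots, z_m]$ and $w \in (A'_f)^m$, we have $P(w + f^Nz) - P(w) \in A'[z]$ for $N \gg 0$.
\end{lem}
\begin{proof}
The map $f^jA/f^{j+1}A \to f^jA'/f^{j+1}A'$ is bijective for every $j \in \Z$. Hence so is $A_f/f^NA \to A'_f/f^NA'$, which proves (1). Part (2) holds because $P(w+z) - P(w)$ has no constant term.
\end{proof}

We use the presentation lemma of Gabber in the following form.

\begin{lem}\label{lem:gabber}
Let $U$ be a smooth affine variety, let $0 \neq f \in k[U]$, and let $u \in U$ be a point where $f$ vanishes. Then there are a localization $\sO \subset \sO_{U,u}$ of $k[U]$, a local ring $Q$ of an affine space, a polynomial $F \in Q[s]$ with a coefficient in $Q^{\times}$, and an analytic isomorphism $Q[s] \to \sO$ along $F$, such that $\sO_F = \sO_f$.
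\end{lem}
\begin{proof}
Let $d = \dim U$ and let $Z$ be the reduced zero locus of $f$. By \cite[Theorem~3.1.1]{CTHK}, there are an open neighborhood $U'$ of $u$, an open $V \subset \A^{d-1}$, and an \'etale map $\varphi: U' \to V \times \A^1$ with the following properties. The scheme $Z' = Z \cap U'$ is finite over $V$, the map $\varphi|_{Z'}$ is a closed immersion, and $\varphi^{-1}(\varphi(Z')) = Z'$. Let $Q$ be the local ring of $V$ at the image of $u$. Let $\sO$ be the semi-local ring of $U$ at the finitely many points of $Z'$ over this image. Since $Q[s]$ is factorial, the divisor $\varphi(Z')$ is defined over $Q$ by a single polynomial $F$. It has a unit coefficient because $Z'$ is finite over $V$. As $\varphi$ is \'etale, $F\sO$ is the radical of $f\sO$. So $\sO_F = \sO_f$, and both $Q[s]/(F)$ and $\sO/F\sO$ are the coordinate ring of $Z' \times_V \Spec Q$.
\end{proof}

\section{Split parametrizations}\label{sec:split}

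\subsection{Inessential morphisms}\label{subsec:inessential}
A split parametrization is a condition at the generic point. We show that it propagates to all points of a smooth variety.

\begin{defn}\label{defn:inessential}
A morphism of schemes $T \to X$ is \emph{inessential} if it factors through an affine space $\A^m$ over $k$. Thus, $x \in X(R)$ is inessential if $x = \pi(w)$ for some morphism $\pi: \A^m \to X$ and some $w \in R^m$.
\end{defn}

A variety has a split parametrization if and only if its generic point is inessential. An inessential point of $X(R)$ lifts along every surjection of algebras $S \to R$.

\begin{lem}\label{lem:inessential-J}
Let $\wt{X} \to X$ be a Jouanolou device. A morphism $T \to \wt{X}$ is inessential if and only if the composite $T \to X$ is. In particular, if $X$ has a split parametrization, then so does $\wt{X}$.
\end{lem}
\begin{proof}
If $T \to X$ factors through $\A^m$, then $T \to \wt{X}$ factors through $\A^m \times_X \wt{X}$. This is a vector bundle over $\A^m$, hence a retract of an affine space. The converse is clear.
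\end{proof}

\begin{lem}\label{lem:clear}
Let $X$ be an affine scheme of finite type, and let $Q$ be a local ring of an affine space. Let $Y \in X(Q[z_1, \cdots, z_n])$. If $Y(c) \in X(k)$ for some $c \in Q^n$, then $Y$ is inessential.
\end{lem}
\begin{proof}
After a translation, we may assume that $c = 0$. Write $Q$ as a localization of $k[y_1, \cdots, y_d]$, and let $e \in k[y] \cap Q^{\times}$ be a common denominator of the coefficients of $Y$. Since the constant term of $Y$ has coordinates in $k$, the tuple $Y(ez)$ has coordinates in $k[y,z]$. It defines a morphism $\pi: \A^{d+n} \to X$ with $Y = \pi(y, z/e)$.
\end{proof}

\begin{prop}\label{prop:purity}
Let $X$ be an affine scheme of finite type or a smooth variety. Let $R$ be a local ring of a smooth variety, with fraction field $K$. If the image of $x \in X(R)$ in $X(K)$ is inessential, then $x$ is inessential.
\end{prop}
\begin{proof}
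If $X$ is a smooth variety, then $x$ lifts to a Jouanolou device. So by Lemma~\ref{lem:inessential-J}, we may assume that $X$ is affine. Write $R = \sO_{U,u}$ for a smooth affine variety $U$ with $x \in X(k[U])$. By assumption, $x = \pi(w)$ for some $\pi: \A^m \to X$, some $0 \neq f \in k[U]$ and some $w \in (k[U]_f)^m$. We may assume that $f$ vanishes at $u$, for otherwise we are done. Choose $Q[s] \to \sO$ and $F$ as in Lemma~\ref{lem:gabber}.

By Lemma~\ref{lem:approx}(2), there is an $N$ such that $\pi(w + F^Nz)$ has coordinates in $\sO[z]$. By Lemma~\ref{lem:approx}(1), we can write $w = w_0 + F^N\delta$ with $w_0 \in (Q[s]_F)^m$ and $\delta \in \sO^m$. Put
$$Y(s,z) = \pi(w_0 + F^Nz) \in X(Q[s]_F[z]).$$
Its image over $\sO_F[z]$ is $\pi(w + F^N(z - \delta))$, which has coordinates in $\sO[z]$. Hence $Y \in X(Q[s,z])$, again by Lemma~\ref{lem:approx}(1). The map $Q[s,z] \to \sO \subset R$ given by $z \mapsto \delta$ sends $Y$ to $x$. So it suffices to show that $Y$ is inessential.

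Since $k$ is infinite and $F$ has a unit coefficient, there is an $s_0 \in k$ with $F(s_0) \in Q^{\times}$. For $z_0 = -w_0(s_0)/F(s_0)^N \in Q^m$, we have $Y(s_0,z_0) = \pi(0) \in X(k)$. We conclude by Lemma~\ref{lem:clear}.
\end{proof}

\begin{cor}\label{cor:charts}
A smooth variety $X$ with a split parametrization is covered by open subsets whose inclusions into $X$ are inessential. In particular, every point of $X$ with values in a local algebra is inessential.
\end{cor}
\begin{proof}
For each $p \in X$, the map $\Spec \sO_{X,p} \to X$ is inessential by Proposition~\ref{prop:purity}. Its factorization spreads out to a neighborhood of $p$.
\end{proof}

\subsection{Rational varieties}\label{subsec:examples}
Recall that a variety $X$ is \emph{retract rational} if the inclusion of some dense open subset of $X$ factors through an open subset of an affine space. Rational and stably rational varieties are retract rational.

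\begin{prop}\label{prop:examples}
The following smooth varieties have split parametrizations. $(1)$ Those that receive a birational morphism from an affine space. $(2)$ The complements of closed subsets of codimension at least two in affine spaces. $(3)$ The proper retract rational ones. Conversely, a variety with a split parametrization is retract rational.
\end{prop}
\begin{proof}
Part (1) and the converse hold by definition. For (2), let $Z \subset \A^n$ be closed of codimension at least two. Since $k$ is infinite, we can choose affine coordinates such that no coordinate axis meets $Z$, even after taking the closures in $\P^n$. The projection along the $i$-th axis is then finite on $Z$, and the image of $Z$ misses the origin. So there is a polynomial $h_i$, independent of $x_i$, that vanishes on $Z$ and not at the origin. Define a morphism $\A^n \to \A^n$, $t \mapsto x$, recursively by
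$$x_i = t_i \, h_i(x_1, \cdots, x_{i-1}, 0, \cdots, 0).$$
It is birational. For a geometric point $t$, let $p_i = (x_1, \cdots, x_i, 0, \cdots, 0)$. We have $p_0 \notin Z$, and for each $i$, either $p_i = p_{i-1}$ or $h_i(p_i) = h_i(p_{i-1}) \neq 0$. Hence $p_n \notin Z$, and (2) follows from (1).

For (3), there is a morphism $r$ from an open subset of some $\A^n$ to $X$ that has a rational section. As $X$ is proper, $r$ extends to $\A^n \setminus Z$, where $Z$ has codimension at least two. The section is a $k(X)$-point of $\A^n \setminus Z$, which is inessential by (2) and Corollary~\ref{cor:charts}. So is its image under $r$, the generic point of $X$.
\end{proof}

\subsection{Sprays and the diagonal}\label{subsec:sprays}
Let $X$ be a smooth \emph{affine} variety with a split parametrization. A \emph{spray} on $X$ is a morphism $\sigma: X \times \A^m \to X$ with $\sigma(x,0) = x$. If $\sigma$ and $\sigma'$ are sprays, then so is their composite $(x,v,v') \mapsto \sigma'(\sigma(x,v),v')$.

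A \emph{chart} is a triple $(h, \tau, \pi)$, where $0 \neq h \in k[X]$, and $\tau: X_h \to \A^m$ and $\pi: \A^m \to X$ are morphisms such that $\pi \circ \tau$ is the inclusion. By Corollary~\ref{cor:charts}, there are charts $(h_i, \tau_i, \pi_i)$, $1 \le i \le r$, such that the $h_i$ generate the unit ideal. For each chart, the formula
\begin{equation}\label{eqn:spray}
\sigma(x,v) = \pi(\tau(x) + h(x)^c v)
\end{equation}
has coordinates in $k[X][v]$ for $c \gg 0$, so it defines a spray on all of $X$. We fix such a $c$ and call $\sigma$ the spray of the chart.

By a \emph{Zariski pair} $(B,I)$, we mean a noetherian algebra $B$ with an ideal $I$ contained in its Jacobson radical.

\begin{lem}\label{lem:one-chart}
Let $(h,\tau,\pi)$ be a chart with spray $\sigma$. Let $(B,I)$ be a Zariski pair, let $y \in X(B)$, and let $b = h(y)$. There is an $M \ge 1$ such that for every $x \in X(B)$ with $x \equiv y \bmod b^MI$, we have $y = \sigma(x,v)$ for some $v \in I^{\oplus m}$.
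\end{lem}
\begin{proof}
Write $\tau = p/h^a$ with $p \in k[X]^m$. Choose $e \ge 0$ such that $b^e$ kills the kernel of $B \to B_b$. Then $b^eB \to B_b$ is injective. We take $M = a+c+e+1$.

If $x \equiv y \bmod b^MI$, then $h(x) = bu$ for some $u \in 1 + b^{M-1}I$, and $u$ is a unit. Moreover, $u^ap(y) - p(x) = b^{M-1}\epsilon$ for some $\epsilon \in I^{\oplus m}$. Put $v = b^eu^{-a-c}\epsilon$. Over $B_b$, we have
$$h(x)^c v = \frac{u^ap(y) - p(x)}{b^au^a} = \tau(y) - \tau(x),$$
so that $\sigma(x,v) = y$ over $B_b$ by \eqref{eqn:spray}. We also have $\sigma(x,v) \equiv x \equiv y \bmod b^eB$. Hence $\sigma(x,v) = y$.
\end{proof}

The next result is our substitute for a transitive group action.

\begin{prop}\label{prop:diagonal}
There are a spray $\sigma: X \times \A^m \to X$, a function $g$ on $X \times X$ equal to $1$ on the diagonal, and a morphism $v: (X \times X)_g \to \A^m$ equal to $0$ on the diagonal, such that $\sigma(x, v(x,y)) = y$ on $(X \times X)_g$.
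\end{prop}
\begin{proof}
Let $(B,I)$ be a Zariski pair and let $y \in X(B)$. Say that $x \in X(B)$ \emph{reaches $y$} if $y = \sigma(x,v)$ for some spray $\sigma$ and some tuple $v$ in $I$. Let $J_j = (h_1(y), \cdots, h_j(y)) \subset B$. We claim that for each $0 \le j \le r$, there is an $M_j$ such that every $x \equiv y \bmod J_j^{M_j}I$ reaches $y$.

For $j = 0$, we take $M_0 = 1$. Given $M_{j-1}$, let $\bar{B} = B/J_{j-1}^{M_{j-1}}I$. Let $M$ be the integer of Lemma~\ref{lem:one-chart} for the $j$-th chart, the Zariski pair $(\bar{B}, I\bar{B})$ and the image of $y$. Put $M_j = M_{j-1} + M$, so that $J_j^{M_j} \subset J_{j-1}^{M_{j-1}} + (h_j(y)^M)$. If $x \equiv y \bmod J_j^{M_j}I$, then the lemma applies to the image of $x$ in $X(\bar{B})$. We lift the tuple that it gives to a tuple $v$ in $I$. For the spray $\sigma_j$ of the $j$-th chart, we then have $\sigma_j(x,v) \equiv y \bmod J_{j-1}^{M_{j-1}}I$. Thus $\sigma_j(x,v)$ reaches $y$, and so does $x$, by composing the sprays. This proves the claim.

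Since $J_r = B$, every $x \equiv y \bmod I$ reaches $y$. Now let $I_0 \subset k[X \times X]$ be the ideal of the diagonal, let $B$ be the localization of $k[X \times X]$ at $1 + I_0$, let $I = I_0B$, and let $x,y$ be the two projections. We obtain a relation $y = \sigma(x,v)$ over $B$. It already holds after inverting a single element $g \in 1 + I_0$.
\end{proof}

\section{Extension of homotopies}\label{sec:extension}

We prove that the extension of homotopies is a local problem, and then solve the local problem for smooth algebras. Until the proof of Theorem~\ref{thm:Main-1}, $X$ is a smooth affine variety with a split parametrization.

\subsection{A local-global principle}\label{subsec:local-global}
In this subsection, $S \to R$ is an arbitrary surjection of algebras. We are given $H \in X(R[t])$ and a lift $a \in X(S)$ of $H(0)$. For $f \in S$, we say that \emph{$H$ lifts over $S_f$} if its image in $X(R_f[t])$ comes from $X(S_f[t])$. No condition is imposed on the value of this lift at $t=0$.

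\begin{lem}\label{lem:cutoff}
If $H$ lifts over $S_f$, then for some $N \ge 0$, the homotopy $H(f^Nt)$ has a lift $G \in X(S[t])$ with $G(0) = a$.
\end{lem}
\begin{proof}
Let $G_1 \in X(S_f[t])$ lift $H$, and let $\sigma, g, v$ be as in Proposition~\ref{prop:diagonal}. The point $(G_1(0),a)$ lies on the diagonal over $R_f$. Hence $\gamma = g(G_1(0),a) \in S_f$ maps to $1$ in $R_f$, and $v(G_1(0),a)$ maps to $0$. So
$$G_2(t) = \sigma\bigl(G_1(t), v(G_1(0),a)\bigr) \in X((S_f)_{\gamma}[t])$$
still lifts $H$, and $G_2(0) = a$. By Lemma~\ref{lem:dilation}(1), some $G_2(\gamma^nt)$ is the image of a homotopy $G_3 \in X(S_f[t])$ with $G_3(0) = a$. This too lifts $H$, because $\gamma$ maps to $1$. By the same lemma, some $G_3(f^Nt)$ is the image of a homotopy $G \in X(S[t])$ with $G(0) = a$. The image of $G$ in $X(R[t])$ agrees with $H(f^Nt)$ at $t=0$ and over $R_f$. By Lemma~\ref{lem:dilation}(2), the two become equal after a further substitution $t \mapsto f^{N'}t$.
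\end{proof}

\begin{prop}\label{prop:local-global}
Suppose that $H$ lifts over each of $S_{f_1}, \cdots, S_{f_n}$, where the images of the $f_i$ generate the unit ideal of $R$. Then $H$ has a lift $G \in X(S[t])$ with $G(0) = a$.
\end{prop}
\begin{proof}
We construct inductively integers $N_j$ and lifts $G_j \in X(S[t_1, \cdots, t_j])$ of $H(\sum_{i \le j} f_i^{N_i}t_i)$ with $G_j(0, \cdots, 0) = a$. Let $G_0 = a$. Given $G_{j-1}$, consider the surjection $S[t_1, \cdots, t_{j-1}] \to R[t_1, \cdots, t_{j-1}]$ and the homotopy $H(\sum_{i<j} f_i^{N_i}t_i + t)$. Its value at $t=0$ lifts to $G_{j-1}$. The homotopy itself lifts after inverting $f_j$, by substitution into a lift of $H$ over $S_{f_j}$. So Lemma~\ref{lem:cutoff} gives $N_j$ and $G_j$. Finally, choose $c_i \in S$ such that $\sum_i c_if_i^{N_i}$ maps to $1$ in $R$, and let $G(t) = G_n(c_1t, \cdots, c_nt)$.
\end{proof}

\subsection{Homotopies over a field}\label{subsec:field}
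We next lift homotopies from a field to a discrete valuation ring. In this subsection, $S$ is a discrete valuation ring containing $k$, with uniformizer $\varpi$, residue field $K$ and fraction field $L$.

\begin{lem}\label{lem:monogenic}
Let $E$ be a flat quasi-finite $S$-algebra of finite type. Suppose that $t \in E$ generates the $K$-algebra $E/\varpi E$, and that $E[1/\varpi]$ is a finite product of $L$-algebras, each generated by one element. Then the $S$-algebra $E$ is generated by an element $t' \in t + \varpi E$.
\end{lem}
\begin{proof}
Let $\wh{S}$ and $\wh{L}$ be the completions. Since $\wh{S}$ is henselian, $\wh{E} = E \otimes_S \wh{S}$ is a product $E_1 \times E_2$, where $E_1$ is finite over $\wh{S}$ and $\varpi$ is invertible in $E_2$ (\cite[18.5.11]{EGA}). Here $E_1$ is free over $\wh{S}$, and $E_1/\varpi E_1 = E/\varpi E$. The $\wh{L}$-algebra $E_2$ has finite dimension $d$, and it is a finite product of algebras with one generator each. As $\wh{L}$ is infinite, we can translate these generators so that their minimal polynomials are pairwise coprime. Hence $E_2$ has a single generator $\theta$.

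In the finite-dimensional $\wh{L}$-vector space $\wh{E}[1/\varpi] = E_1[1/\varpi] \times E_2$, let $\Omega$ be the set of pairs $(t_1,t_2)$ such that $t_1 \in t + \varpi E_1$, the element $t_2$ is a unit that generates $E_2$ over $\wh{L}$, and the characteristic polynomial of $t_2^{-1}$ lies in $T^d + \varpi\wh{S}[T]$. This set is open. It contains $(t, \theta + \varpi^{-j})$ for $j \gg 0$. So it contains an element $t' = (t_1,t_2)$ of the dense subspace $E[1/\varpi]$. We have $t' - t \in \varpi\wh{E} \cap E[1/\varpi] = \varpi E$.

By Nakayama's lemma, $t_1$ generates $E_1$ over $\wh{S}$. By the Cayley-Hamilton theorem, $P(t_2) = 0$ for some $P \in 1 + \varpi\wh{S}[T]$. So $\varpi$ is invertible in $\wh{S}[t_2]$, and $t_2$ generates $E_2$ over $\wh{S}$. Since $P(t_1) \in 1 + \varpi E_1$ is a unit, the kernels of the two surjections $\wh{S}[T] \to E_i$ are comaximal. Thus $t'$ generates $\wh{E}$ over $\wh{S}$. By faithful flatness, it generates $E$ over $S$.
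\end{proof}

\begin{prop}\label{prop:dvr}
The map $X(S[t]) \to X(K[t])$ is surjective.
\end{prop}
\begin{proof}
Let $H \in X(K[t])$. Choose a chart $(h,\tau,\pi)$ such that $f = h(H) \in K[t]$ is non-zero, so that $H = \pi(\tau(H))$ over $K[t]_f$. If $f$ is constant, then $H$ is inessential and it lifts. So assume that $f$ is not constant. We will lift $\tau(H)$ in such a way that its poles still disappear upon applying $\pi$.

Let $\sO = \prod_{\mathfrak{p}} S[t]_{\mathfrak{p}}$, where $\mathfrak{p}$ runs over the finitely many maximal ideals that contain $\varpi$ and whose images in $K[t]$ contain $f$. By Corollary~\ref{cor:charts}, the image of $H$ in $X(\sO/\varpi\sO)$ lifts, factor by factor, to some $H' \in X(\sO)$. Put $b = h(H')$. In each factor, $b$ is a non-unit that is not divisible by $\varpi$.

We check that $E = \sO/b^2\sO$ satisfies the hypotheses of Lemma~\ref{lem:monogenic}. Each of its factors is a local ring of an algebra $S[t]/(q)$ with $q \notin \varpi S[t]$. The latter algebra is flat and quasi-finite over $S$. It has finitely many primes, so each of its local rings is obtained by inverting one element. After inverting $\varpi$, such a local ring becomes a direct factor of $L[t]/(q)$. Finally, $E/\varpi E = K[t]/(f^2)$. Hence there is a $t' \in t + \varpi\sO$ such that the $S$-algebra map
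$$\phi: S[t] \to \sO, \qquad t \mapsto t',$$
is surjective modulo $b^2$. Modulo $\varpi$, the map $\phi$ is the canonical one.

Since $\sO/b\sO$ is flat and quasi-finite over $S$, Gauss's lemma shows that the kernel of the surjection $S[t] \to \sO/b\sO$ is generated by a polynomial $F \notin \varpi S[t]$. As $b$ lies in the image of $\phi$ modulo $b^2$, we have $b \in \phi(F)\sO + b^2\sO$. But $b$ lies in the Jacobson radical, so $b\sO = \phi(F)\sO$. Thus $\phi$ is an analytic isomorphism along $F$. Reducing the isomorphism $S[t]/(F) \simeq \sO/b\sO$ modulo $\varpi$, we see that $F$ and $f$ generate the same ideal of $K[t]$.

Put $w' = \tau(H') \in (\sO_b)^m$, so that $\pi(w') = H'$. By Lemma~\ref{lem:approx}(2), there is an $N$ such that $\pi(w' + b^Nz)$ has coordinates in $\sO[z]$. Choose a lift $w_1 \in (S[t]_F)^m$ of $\tau(H) \in (K[t]_f)^m$. Then $w' \equiv \phi(w_1) \bmod \varpi\sO_b$. By Lemma~\ref{lem:approx}(1), we can write
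$$w' - \phi(w_1) = \varpi(\phi(w_2) + b^N\delta), \qquad w_2 \in (S[t]_F)^m, \ \delta \in \sO^m.$$
Let $G = \pi(w_1 + \varpi w_2) \in X(S[t]_F)$. Its image $\phi(G) = \pi(w' - b^N\varpi\delta)$ has coordinates in $\sO$. Hence $G \in X(S[t])$ by Lemma~\ref{lem:approx}(1). The reduction of $G$ modulo $\varpi$ equals $H$ over $K[t]_f$, hence over $K[t]$.
\end{proof}

\subsection{Homotopies over smooth algebras}\label{subsec:smooth}

\begin{prop}\label{prop:local}
If $R$ is a local ring of a smooth variety, then every $H \in X(R[t])$ is inessential.
\end{prop}
\begin{proof}
We first show that the image $H_K$ of $H$ over the fraction field $K$ of $R$ is inessential. The field $K$ is a finite separable, hence simple, extension of a purely transcendental extension of $k$. So it is the residue field of a discrete valuation ring $Q$ that is a local ring of an affine space. By Proposition~\ref{prop:dvr}, $H_K$ lifts to some $G \in X(Q[t])$. Choose a chart $(h,\tau,\pi)$ with $h(G(0)) \in Q^{\times}$, and let $\sigma$ be its spray. By \eqref{eqn:spray}, the point $Y = \sigma(G(t),v) \in X(Q[t,v])$ takes the value $\pi(0) \in X(k)$ at $t=0$ and $v = -\tau(G(0))/h(G(0))^c$. By Lemma~\ref{lem:clear}, $Y$ is inessential. Hence so are its specializations $G$ and $H_K$.

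Write $H_K = \pi'(w(t))$, where $\pi': \A^n \to X$ is a morphism and $w \in K[t]^n$ has degree at most $e$. Let $d = e \cdot \deg \pi'$. Let $X_d$ be the affine scheme of finite type whose points over an algebra $B$ are the elements of $X(B[t])$ with coordinates of degree at most $d$. Then $H \in X_d(R)$. Composition with $\pi'$ is a morphism to $X_d$ from the affine space of $n$-tuples of polynomials of degree at most $e$. So $H_K$ is an inessential point of $X_d$. By Proposition~\ref{prop:purity}, $H: \Spec R \to X_d$ factors through an affine space $\A^l$. This means that $H: \Spec R[t] \to X$ factors through $\A^l \times \A^1$.
\end{proof}

\begin{thm}[Homotopy extension theorem]\label{thm:HEP}
Let $S \to R$ be a surjection of algebras, where $R$ is smooth. Let $H \in X(R[t])$, and let $a \in X(S)$ be a lift of $H(0)$. Then $H$ has a lift $G \in X(S[t])$ with $G(0) = a$.
\end{thm}
\begin{proof}
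By Proposition~\ref{prop:local}, each point of $\Spec R$ has a neighborhood $\Spec R_f$, with $f \in S$, such that the image of $H$ in $X(R_f[t])$ is inessential. Then $H$ lifts over $S_f$. Now apply Proposition~\ref{prop:local-global}.
\end{proof}

\begin{cor}\label{cor:universal}
Let $R$ be a smooth algebra and let $H \in X(R[t])$. There are a morphism $G: X \times \A^m \times \A^1 \to X$ with $G(x,z,0) = x$ and a tuple $w \in R^m$, such that $H(t) = G(H(0),w,t)$.
\end{cor}
\begin{proof}
Let $w$ be a tuple of generators of $R$. Apply Theorem~\ref{thm:HEP} to the closed immersion $(H(0),w): \Spec R \to X \times \A^m$, where $a$ is the projection to $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-1}]
Let $S \to R$ be a surjection with kernel $I$, where $R$ is smooth. We have to show that $\Sing X(S) \to \Sing X(R)$ is a Kan fibration. The first assertion of the theorem is the case $R = 0$.

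Suppose first that $X$ is affine. Given a horn in $\Delta[n]$, choose coordinates $\Delta^n = \Spec k[t_1, \cdots, t_n]$ in which its faces are $t_i = 0$ for $1 \le i \le n$. We write $\mathbf{t} = (t_1, \cdots, t_n)$. We are given $\bar{y} \in X(R[\mathbf{t}])$ and lifts $x_i \in X(S[\mathbf{t}]/(t_i))$ of its restrictions to these faces, which agree on the pairwise intersections. By induction on $j$, we construct a lift $y_j \in X(S[\mathbf{t}])$ of $\bar{y}$ that restricts to $x_i$ for $1 \le i \le j$.

For $j=0$, consider the homotopy $\lambda \mapsto \bar{y}(\lambda\mathbf{t})$ over the smooth algebra $R[\mathbf{t}]$. Its initial value $\bar{y}(0)$ lifts to $x_1(0)$. By Theorem~\ref{thm:HEP}, the homotopy lifts to $S[\mathbf{t}]$, and we let $y_0$ be the value of the lift at $\lambda = 1$. Given $y_{j-1}$, write $S[\mathbf{t}] = S'[t_j]$, where $S'$ is the polynomial algebra in the other variables. The points $y_{j-1}|_{t_j=0}$ and $x_j$ of $X(S')$ are congruent modulo
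$$I' = IS' \cap t_1S' \cap \cdots \cap t_{j-1}S'.$$
Apply Proposition~\ref{prop:local-global} to $S' \to S'/I'$, to the reduction of $y_{j-1}$ regarded as a homotopy in $t_j$, and to $a = x_j$. Its hypothesis holds with $f_1 = 1$. We obtain $y_j$ with $y_j|_{t_j=0} = x_j$ and $y_j \equiv y_{j-1} \bmod I'[t_j]$, as needed. The simplex $y_n$ solves the lifting problem.

In general, let $\wt{X}$ be a Jouanolou device of $X$. By Lemma~\ref{lem:inessential-J}, the affine case and Lemma~\ref{lem:jouanolou}, the composite $\Sing \wt{X}(S) \to \Sing \wt{X}(R) \to \Sing X(R)$ is a Kan fibration. By Lemma~\ref{lem:jouanolou}, every horn in $\Sing X(S)$ lifts to $\Sing \wt{X}(S)$. We solve the lifting problem there and project the solution to $X$.
\end{proof}

\section{Affine Nisnevich excision}\label{sec:excision}

We verify the criterion of Theorem~\ref{thm:AHW}. Until the proof of Theorem~\ref{thm:Main-2}, $X$ is a smooth affine variety with a split parametrization, and $R \to R'$ is a map of smooth algebras that is an analytic isomorphism along $f$.

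\subsection{A model for the homotopy pull-back}\label{subsec:model}
Let $D$ be a polynomial algebra over $k$. We call a point of $X(R'_f \otimes D)$ \emph{integral} if its coordinates lie in $R' \otimes D$, that is, if it belongs to the subset $X(R' \otimes D)$. By Lemma~\ref{lem:approx}(1), the points of $X(R_f \otimes D)$ with integral image are exactly those of $X(R \otimes D)$.

Let $\sP(D)$ be the set of pairs $(a,H)$, where $a \in X(R_f \otimes D)$ and $H \in X(R'_f \otimes D[t])$, such that $H(0)$ is the image of $a$ and $H(1)$ is integral. Let $\sP_0(D)$ be the subset of pairs in which $H$ itself is integral. We obtain simplicial sets $P_0 = \sP_0(k[\Delta^{\bullet}]) \subset P = \sP(k[\Delta^{\bullet}])$. The constant homotopies define a map $\Sing X(R) \to P_0$.

\begin{lem}\label{lem:model}
The simplicial sets $P$ and $P_0$ are Kan complexes. The first is a homotopy pull-back of $\Sing X(R_f) \to \Sing X(R'_f) \leftarrow \Sing X(R')$, and the map $\Sing X(R) \to P_0$ is a weak-equivalence.
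\end{lem}
\begin{proof}
For a smooth algebra $B$, evaluation at $t = 0, 1$ is a surjection $B[t] \to B \times B$. By \S\ref{subsec:naive} and Theorem~\ref{thm:Main-1}, the sequence
$$\Sing X(B) \to \Sing X(B[t]) \to \Sing X(B) \times \Sing X(B)$$
factors the diagonal of a Kan complex into a weak-equivalence and a Kan fibration. By definition, $P$ is the pull-back of this fibration, for $B = R'_f$, to the Kan complex $\Sing X(R_f) \times \Sing X(R')$. This gives the assertions on $P$. Taking $B = R'$, we see that evaluation at $0$ is a trivial Kan fibration $\Sing X(R'[t]) \to \Sing X(R')$. Its pull-back to $\Sing X(R)$ is $P_0$, and the constant homotopies give a section.
\end{proof}

\subsection{The excision theorem}\label{subsec:excision}

\begin{prop}\label{prop:excision}
The inclusion $P_0 \subset P$ is a weak-equivalence.
\end{prop}
\begin{proof}
Both are Kan complexes. So it suffices to show that for $n \ge 0$, every map $(\Delta[n], \partial\Delta[n]) \to (P,P_0)$ can be deformed, through maps of pairs, to a map into $P_0$. Let $D = k[\Delta^n]$. Such a map is a pair $(a,H) \in \sP(D)$ such that the restriction of $H$ to each proper face of $\Delta^n$ is integral.

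A $j$-simplex of $\Delta[n] \times \Delta[1]$ determines an affine map $\Delta^j \to \Delta^n \times \Delta^1 = \Spec D[s]$. By pull-back along these maps, an element of $\sP(D[s])$ gives a simplicial homotopy $\Delta[n] \times \Delta[1] \to P$ between its values at $s=0$ and $s=1$. It is a homotopy of pairs if the second component of the element is integral over each proper face of $\Delta^n$. We use two such homotopies.

By Corollary~\ref{cor:universal} for the smooth algebra $R'_f \otimes D$, we can write $H = G(a,w,t)$, where $G$ is defined over $k$, $G(x,z,0) = x$, and $w \in (R'_f \otimes D)^m$. By Lemma~\ref{lem:approx}(2), there is an $N$ such that $G(a, w + f^Nz, t) - H$ has coordinates in $R' \otimes D[z,t]$. By Lemma~\ref{lem:approx}(1), there are $w_1 \in (R_f \otimes D)^m$ and $\delta \in (R' \otimes D)^m$ with $w_1 = w + f^N\delta$ over $R'_f \otimes D$. Put
$$H_s = G(a, w + sf^N\delta, t).$$
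We have $H_s(0) = a$, and $H_s - H$ has coordinates in $R' \otimes D[s,t]$. So $H_s$ is integral at $t=1$ and over each proper face. Thus $(a,H_s) \in \sP(D[s])$ is a homotopy of pairs from $(a,H)$ to $(a,H_1)$.

The homotopy $H_1 = G(a,w_1,t)$ is now defined over $R_f \otimes D$. Hence
$$\bigl(H_1(s), \ H_1(s + (1-s)t)\bigr)$$
is an element of $\sP(D[s])$. Its second component is integral over each proper face, because $H_1$ is. Its value at $s=0$ is $(a,H_1)$. Its value at $s=1$ is the constant homotopy at the integral point $H_1(1)$, which lies in $P_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-2}]
By Theorem~\ref{thm:AHW}, we have to show that the squares \eqref{eqn:square} are homotopy Cartesian. By Lemmas~\ref{lem:jouanolou} and \ref{lem:inessential-J}, we may assume that $X$ is affine. Since $\Sing X$ preserves finite products of algebras, we may assume that $R$ is a domain. If $f=0$, then $R = R'$ and there is nothing to prove. Otherwise, $f$ is a non-zero-divisor in $R$, and also in $R'$ by flatness. So $R \to R'$ is an analytic isomorphism along $f$. By Lemma~\ref{lem:model} and Proposition~\ref{prop:excision}, the map from $\Sing X(R)$ to the homotopy pull-back $P$ is a weak-equivalence. This proves the first assertion. The second one follows from Proposition~\ref{prop:examples}(3).
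\end{proof}

\section{The Oka principle with interpolation}\label{sec:oka}

\subsection{Homotopy classes of morphisms}\label{subsec:classes}
Two vertices in the same component of a Kan complex are joined by an edge. So Theorems~\ref{thm:Main-1} and \ref{thm:Main-2} give:

\begin{cor}\label{cor:classes}
Let $X$ be a smooth variety with a split parametrization, and let $U$ be a smooth affine scheme. Every class in $[U,X]_{\A^1}$ contains a morphism. Two morphisms have the same class if and only if they are the two ends of a single homotopy $U \times \A^1 \to X$.
\end{cor}

A Jouanolou device $\wt{Y} \to Y$ is a motivic weak-equivalence. So for every smooth variety $Y$, this describes $[Y,X]_{\A^1}$ in terms of the morphisms $\wt{Y} \to X$.

\subsection{Interpolation and retract rationality}\label{subsec:interpolation}

\begin{defn}\label{defn:oka}
A smooth variety $X$ has the \emph{motivic Oka property} if for every closed immersion $W \subset U$ of smooth affine schemes, every morphism $x: W \to X$, and every $\xi \in [U,X]_{\A^1}$ that restricts to the class of $x$, there is a morphism $U \to X$ of class $\xi$ that extends $x$.
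\end{defn}

\begin{thm}\label{thm:oka}
A smooth variety has a split parametrization if and only if it is $\A^1$-connected and has the motivic Oka property. In particular, a smooth proper $\A^1$-connected variety has the motivic Oka property if and only if it is retract rational.
\end{thm}
\begin{proof}
Suppose that $X$ has a split parametrization, and let $W \subset U$, $x$ and $\xi$ be as in Definition~\ref{defn:oka}. By Corollary~\ref{cor:classes}, the class $\xi$ contains a morphism $a$, and there is a homotopy from $a|_W$ to $x$. By Theorem~\ref{thm:Main-1}, it extends to a homotopy on $U$ that starts at $a$. Its other end is the required morphism.

For the $\A^1$-connectedness, cover $X$ by non-empty open subsets $V_i$ whose inclusions factor through morphisms $\pi_i: \A^{m_i} \to X$, using Corollary~\ref{cor:charts}. By Corollary~\ref{cor:classes}, every class is Zariski locally that of a constant morphism $\pi_i(0)$. The set $V_i \cap V_j$ has a rational point, because its preimage under $\pi_i$ is a non-empty open subset of an affine space. This point is homotopic to both $\pi_i(0)$ and $\pi_j(0)$. Hence all classes are locally equal.

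Conversely, suppose that $X$ is $\A^1$-connected and has the motivic Oka property. The presheaf $[-,X]_{\A^1}$ has a single element in its Nisnevich stalks at $\Spec k$ and at the generic point of $X$. So there are a class $\xi \in [\Spec k, X]_{\A^1}$ and a dense affine open $V \subset X$, such that the class of the inclusion of $V$ is the pull-back of $\xi$. Choose a closed immersion $V \subset \A^m$. The motivic Oka property, applied to the pull-back of $\xi$ to $\A^m$, extends the inclusion to a morphism $\A^m \to X$. This is a split parametrization. The last assertion follows from Proposition~\ref{prop:examples}.
\end{proof}

The $\A^1$-connectedness of smooth proper retract rational varieties is not new; see \cite{AM} and \cite{BR}.

\begin{cor}\label{cor:null}
Let $X$ be a smooth variety with a split parametrization, and let $U$ be a smooth affine scheme. A morphism $U \to X$ has the class of a constant morphism in $[U,X]_{\A^1}$ if and only if it factors through an affine space.
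\end{cor}
\begin{proof}
For the forward direction, apply Theorem~\ref{thm:oka} to a closed immersion $U \subset \A^m$ and a constant class on $\A^m$. The other direction holds because affine spaces are $\A^1$-contractible.
\end{proof}

\section{Retracts of affine spaces}\label{sec:retract}

Costa \cite{Costa} asked whether every retract of a polynomial algebra over a field is a polynomial algebra. In positive characteristic, the counterexamples to cancellation in \cite{Gupta} show that this is not so. Our results give three-dimensional examples over $\C$.

\subsection{A homotopical criterion}
Recall that a smooth variety $X$ is \emph{$\A^1$-contractible} if $X \to \Spec k$ is a motivic weak-equivalence.

\begin{thm}\label{thm:retract}
A smooth affine variety is a retract of an affine space if and only if it is $\A^1$-contractible and has a split parametrization.
\end{thm}
\begin{proof}
A retraction $\A^m \to X$ is a split parametrization, and a retract of an $\A^1$-contractible variety is $\A^1$-contractible. Conversely, a variety $X$ with a split parametrization has a rational point. If it is $\A^1$-contractible, then its identity has the class of the constant morphism at this point. By Corollary~\ref{cor:null}, the identity factors through an affine space.
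\end{proof}

\subsection{Koras-Russell threefolds}
For integers $n, r, s \ge 2$ with $r$ and $s$ coprime, the smooth hypersurface
$$X_{n,r,s} = \{x^ny = z^r + w^s + x\} \subset \A^4_{\C}$$
is called a \emph{Koras-Russell threefold of the first kind}. It is not isomorphic to $\A^3$ by \cite{ML} and \cite{KML}, but it is $\A^1$-contractible by the main theorem of \cite{DF}.

\begin{cor}\label{cor:KR}
Each $X_{n,r,s}$ is a retract of an affine space. Thus, its coordinate ring is a retract of a polynomial algebra over $\C$, and is not a polynomial algebra.
\end{cor}
\begin{proof}
By Hensel's lemma, there is a $q \in \C[x]$ with $q^r + 1 + x \equiv 0 \bmod x^n$. The formulas
$$z = q(x) + x^nu, \qquad w = 1 + x^nv, \qquad y = (z^r + w^s + x)/x^n$$
define a morphism $\Spec \C[x,u,v] \to X_{n,r,s}$, which is an isomorphism over $x \neq 0$. So it is a split parametrization, and Theorem~\ref{thm:retract} applies.
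\end{proof}

Theorem~\ref{thm:oka} and Corollary~\ref{cor:KR} together prove Theorem~\ref{thm:Main-3}.

\begin{remk}
Corollary~\ref{cor:KR} does not decide whether the product of $X_{n,r,s}$ with some affine space is an affine space. Our arguments also leave two cases of $\A^1$-naivety untreated. One is that of finite fields, since Proposition~\ref{prop:purity} uses that $k$ is infinite. The other is that of varieties that are algebraically elliptic in the sense of \cite{Gromov} but not retract rational. For these, the morphism $v$ of Proposition~\ref{prop:diagonal} exists only on an \'etale neighborhood of the diagonal.
\end{remk}

\end{document}
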